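\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}

\title[Short Kloosterman sums to composite moduli]{On short Kloosterman sums to composite moduli and a conjecture of Fouvry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain a power saving for incomplete Kloosterman sums below the P\'olya--Vinogradov range, for every modulus without a dominant prime factor, including squares of primes and products of two primes of the same size. We also prove Fouvry's conjecture on short exponential sums to square moduli.
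\end{abstract}

\maketitle

\section{Introduction}

Write $e(x):=e^{2\pi ix}$. For integers $k,q\geq 1$ and $a$, a real number $\beta$ and an interval $I$ containing $|I|$ integers, we consider the sum
\begin{equation}\label{def-K}
K_k(I;a,\beta,q):=\sum_{\substack{n\in I\\ (n,q)=1}}e\left(\frac{a\bar n^k}{q}+\beta n\right),
\end{equation}
where $n\bar n\equiv 1\pmod q$. For $k=1$ this is an incomplete Kloosterman sum. Completion and Weil's theorem give
\begin{equation}\label{PV}
K_k(I;a,\beta,q)\ll_{k,\epsilon}(a,q)^{1/2}q^{1/2+\epsilon}\qquad(|I|\leq q),
\end{equation}
which says nothing when $|I|\leq q^{1/2}$. Much more is expected: Hooley's Hypothesis $R^*$ \cite{Hooley78} predicts square-root cancellation in short Kloosterman sums.

Two methods go beyond \eqref{PV} for an individual modulus. The first is due to Karatsuba \cite{Karatsuba} and was developed by Bourgain and Garaev \cite{BG} and, for $k=2$, by Bourgain \cite{Bourgain}. It handles all moduli and intervals $[1,N]$ with $N\geq q^{\epsilon}$, but it saves only a small power of $\log q$. The second consists in shifting $n$ by multiples of a divisor of $q$. For squarefree $q$, Heath-Brown's $q$-analogue of van der Corput's method \cite{HB} saves a power of $q$ at $|I|=q^{1/2}$ provided that $q$ has a divisor between $q^{\epsilon}$ and $q^{1/2-\epsilon}$. For high powers of a prime $p$, Korolev \cite{Korolev} treated very short intervals by Postnikov's method, subject to $|I|\geq p^{15}$.

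Shifting requires a divisor of $q$ which is much smaller than $|I|$. At $|I|=q^{1/2}$ it therefore gives nothing when $q=p^2$, or when $q=p_1p_2$ with primes $p_1,p_2$ of the same size. These two cases are recorded as open in the recent preprint \cite[\S10.1]{Rstar}. Our main result covers both.

\begin{thm}\label{main}
For every $k\geq 1$ and $\eta>0$ there exists $\delta>0$ such that
\begin{equation}\label{eq-main}
K_k(I;a,\beta,q)\ll_{k,\eta}\big(|I|+q^{1/2}\big)q^{-\delta},
\end{equation}
uniformly for $q$ having no prime factor greater than $q^{1-\eta}$, for $(a,q)=1$, for $\beta\in\R$ and for every interval $I$.
\end{thm}

Thus there is a power saving on every interval of length at least $q^{1/2-\delta/2}$. We deduce Theorem \ref{main} from a more general statement.

\begin{thm}\label{general}
Let $k,h\geq 1$ be integers and $0<\eta\leq 1/2$. There exists $\delta>0$ with the following property. Suppose that $M\leq q$ are positive integers and that $q\mid q_0M^h$ for some squarefree $q_0\leq M^{2-\eta}$. Then
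$$
K_k(I;a,\beta,q)\ll_{k,h,\eta}M^{1-\delta},
$$
uniformly for $(a,q)=1$, $\beta\in\R$ and $|I|\leq M$.
\end{thm}

For instance, if $q=p^h$ with $h$ fixed, there is cancellation on intervals of length $p^{1-\delta/2}$, which do not contain two integers congruent modulo $p$. For square moduli we obtain explicit exponents.

\begin{thm}\label{square}
Let $k\geq 1$, $j=2^{k-1}+2$ and $\delta_k=1/(2j(j+1))$, so that $\delta_1=1/24$ and $\delta_2=1/40$. For every $\epsilon>0$ we have
$$
K_k(I;a,\beta,m^2)\ll_{k,\epsilon}(a,m)^{1/(4j)}m^{1-\delta_k+\epsilon},
$$
uniformly for $m\geq 1$, $a\in\Z$, $\beta\in\R$ and $|I|\leq m$.
\end{thm}

In his work on the Pell equation, Fouvry \cite{Fouvry} conjectured that inequality \eqref{eq-Fouvry} below holds for some $\vartheta<1$, when $m$ and $c$ are odd and $v$ is a fixed power of $4$ (see also \cite[\S1]{Xi}). Towards this conjecture, Bourgain \cite{Bourgain} obtained the logarithmic saving mentioned above, and Xi \cite{Xi} obtained a power saving for $m$ free of large prime factors. We prove it in full.

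\begin{cor}\label{cor-Fouvry}
For every $\vartheta>40/41$ we have
\begin{equation}\label{eq-Fouvry}
\sum_{\substack{N<n\leq N_1,\ (n,m)=1\\ n\equiv c\ (\mathrm{mod}\ v)}}e\left(\frac{a\bar n^2}{m^2}\right)\ll_{\vartheta}(a,m^2)^{1/2}N^{\vartheta},
\end{equation}
uniformly for integers $a,c$ and $m,v\geq 1$, and for $m\leq N\leq m^2$, $N<N_1\leq 2N$.
\end{cor}

In particular, the conditional lower bounds of \cite[Theorem 2]{Fouvry}, which concern the solutions of $t^2-Du^2=1$ with $t+u\sqrt D\leq D^{1/2+\alpha}$, hold unconditionally for $1/2\leq\alpha<41/81$.

Let us describe the argument for $k=1$, $q=p^2$ and $I=[1,p]$. We introduce a small prime $\ell$ and group the pairs $(\ell,n)$ according to the residue $r$ of $\ell n$ modulo $p$. H\"older's inequality produces tuples with $\ell_in_i\equiv r\pmod p$, and we may impose the equation $\sum\pm\ell_i=0$ at almost no cost. This equation forces $\sum\pm\bar n_i\equiv 0\pmod p$. The modulus thus drops from $p^2$ to $p$, while $r$ runs over all residues modulo $p$, and Weil's theorem becomes effective.

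The congruence $\ell_1n_1\equiv\ell_2n_2$ is also the starting point of the amplification method of Duke, Friedlander and Iwaniec \cite{DFI} for Kloosterman fractions, where one averages over the modulus; see Pascadi \cite{Pascadi} for a recent version in terms of residue classes. The use of high moments and mean value theorems goes back to Vinogradov and Karatsuba, and the $p$-adic expansion of the phase to Postnikov. Our method gives nothing beyond \eqref{PV} when $q$ is prime.

\section{Notation}

The letter $p$ denotes a prime, $v_p$ is the $p$-adic valuation and $\Z_p$ is the ring of $p$-adic integers. We write $\tau(n)$ and $\omega(n)$ for the numbers of divisors and of prime factors of $n$. A star on a sum restricts it to invertible residues. We agree that $(0,q)=q$ and $0^0=1$.

For a function $\phi(r)=\sum_{t\bmod Q}c_te(tr/Q)$ of period $Q$ we put
$$
\|\phi\|_A:=\sum_{t\bmod Q}|c_t|.
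$$
This norm is submultiplicative, and it does not change when $r$ is multiplied by an integer prime to $Q$. For a finite set $\cE$ of pairs of nonnegative integers we put
$$
\deg\cE:=\sum_{(x,y)\in\cE}(x+y).
$$

The positive number $\epsilon$ is arbitrarily small and may change from line to line. Implied constants may depend on $k,h,\eta,\epsilon$, and on auxiliary parameters $j,\kappa,\lambda,\cE$ for which there are finitely many possibilities once $k,h,\eta$ are given.

\section{Initial steps}\label{initial}

Let $M$ be a large integer, let $q\leq M^{O(1)}$ and let $|I|\leq M$. After cutting $I$ in two if necessary, we may assume that
\begin{equation}\label{J}
I\subset J:=(BM,(B+1)M]
\end{equation}
for some $B\in\Z$. All our estimates will be uniform in $B$. We write $K$ for the sum \eqref{def-K} and $F(n)$ for its summand, with $F(n)=0$ if $n\notin I$ or $(n,q)>1$.

Fix an integer $j\geq 1$ and a real number $0<\lambda\leq 1/(2j)$. Put $L=M^{\lambda}$, and let $\cL$ be the set of primes in $(L,2L]$ which do not divide $qM$. Since $\omega(qM)\ll\log M$, we have $|\cL|\gg L/\log L$.

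For $\ell\in\cL$ and $1\leq r\leq M$, there is a unique integer $d_\ell(r)\in[0,\ell)$ such that $\ell\mid r+d_\ell(r)M$. Then
$$
n_\ell(r):=BM+\frac{r+d_\ell(r)M}{\ell}
$$
is the integer $n\in J$ satisfying $\ell n\equiv r\pmod M$. Hence $r\mapsto n_\ell(r)$ is a bijection from $\{1,\ldots,M\}$ onto $J\cap\Z$, and
\begin{equation}\label{average}
|\cL|K=\sum_{r=1}^MT(r),\qquad\text{where }\ T(r):=\sum_{\ell\in\cL}F(n_\ell(r)).
\end{equation}

Put $\sigma_i=1$ and $F_i=F$ for $1\leq i\leq j$, and put $\sigma_i=-1$ and $F_i=\overline F$ for $j<i\leq 2j$. By a \emph{configuration} we mean a pair $(\bl,\bd)$ with $\bl\in\cL^{2j}$ and $\bd\in\Z^{2j}$, such that $0\leq d_i<\ell_i$ for all $i$ and $d_i=d_{i'}$ whenever $\ell_i=\ell_{i'}$. To a configuration we attach the integers
$$
b_i:=d_i+B\ell_i,\qquad W_{x,y}:=\sum_{i=1}^{2j}\sigma_i\ell_i^xd_i^y,
$$
and the sum
\begin{equation}\label{def-Sigma}
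\Sigma(\bl,\bd):=\sum_{\substack{1\leq r\leq M\\ \ell_i\mid r+d_iM\ (1\leq i\leq 2j)}}\ \prod_{i=1}^{2j}F_i\left(\frac{r+b_iM}{\ell_i}\right).
\end{equation}

\begin{lem}\label{holder}
Let $\cE$ be a fixed finite set of pairs of nonnegative integers. Let $\cT$ be the set of configurations such that $W_{x,y}=0$ for all $(x,y)\in\cE$, and put
$$
\fS:=\sum_{(\bl,\bd)\in\cT}\Sigma(\bl,\bd).
$$
Then
$$
|K|^{2j}\ll M^{2j-1+\epsilon}L^{\deg\cE-2j}\,\fS.
$$
\end{lem}

\begin{proof}
By \eqref{average} and H\"older's inequality,
$$
|\cL|^{2j}|K|^{2j}\leq M^{2j-1}\sum_{r=1}^M|T(r)|^{2j}.
$$
We expand $T(r)^j$ and sort its terms according to the value of the integer vector
$$
\mathbf v=\Big(\sum_{i=1}^j\ell_i^xd_{\ell_i}(r)^y\Big)_{(x,y)\in\cE}.
$$
This gives $T(r)^j=\sum_{\mathbf v}c_{\mathbf v}(r)$, with $O(L^{\deg\cE})$ values of $\mathbf v$. By Cauchy's inequality,
$$
|T(r)|^{2j}\ll L^{\deg\cE}\sum_{\mathbf v}|c_{\mathbf v}(r)|^2.
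$$
Opening the square and collecting the terms with $d_{\ell_i}(r)=d_i$, we find that $\sum_r\sum_{\mathbf v}|c_{\mathbf v}(r)|^2=\fS$.
\end{proof}

We call an index $i$ \emph{isolated} if $\ell_i\neq\ell_{i'}$ for all $i'\neq i$. Let $u$ be the number of isolated indices, and let $w$ be the number of distinct entries of $\bl$. Then
\begin{equation}\label{wu}
w\leq j+u/2.
\end{equation}
The divisibility conditions in \eqref{def-Sigma} confine $r$ to one class modulo the product $\Lambda$ of these $w$ primes. As $L^w\leq L^{2j}\leq M$, we have the trivial bound
\begin{equation}\label{trivial}
\Sigma(\bl,\bd)\ll ML^{-w}.
\end{equation}
For a given $\bl$, each $r$ occurs for only one $\bd$, so that
\begin{equation}\label{trivial2}
\sum_{\bd}|\Sigma(\bl,\bd)|\leq M.
\end{equation}

\section{Useful lemmata}

\subsection{Complete sums}
We first record the completion method in the form that we need.

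\begin{lem}\label{completion}
Let $Q\geq 1$ be an integer, $\gamma\in\R$, and let $I'$ be an interval. The function
$$
\phi(r)=\sum_{\substack{n\in I'\\ n\equiv r\ (\mathrm{mod}\ Q)}}e(\gamma n)
$$
satisfies $\|\phi\|_A\ll |I'|/Q+\log 2Q$. Consequently, for every function $\Psi$ of period $Q$,
\begin{equation}\label{eq-completion}
\sum_{n\in I'}\Psi(n)e(\gamma n)\ll\left(\frac{|I'|}{Q}+\log 2Q\right)\max_{t\in\Z}\bigg|\sum_{r\bmod Q}\Psi(r)e\left(\frac{tr}{Q}\right)\bigg|.
\end{equation}
\end{lem}

\begin{proof}
The Fourier coefficient $c_t=Q^{-1}\sum_{n\in I'}e((\gamma-t/Q)n)$ is bounded by $Q^{-1}\min(|I'|,\|\gamma-t/Q\|^{-1})$, where $\|\cdot\|$ is the distance to $\Z$. Summing over $t$ gives the first claim. The second follows, since the left-hand side of \eqref{eq-completion} equals $\sum_{r\bmod Q}\Psi(r)\phi(r)$.
\end{proof}

\begin{prop}[Weil; see {\cite[Theorem 2]{MM}}]\label{weil}
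Let $R\in\mathbb F_p(X)$ have numerator and denominator of degree at most $n$, and suppose that $R$ has a pole whose order is prime to $p$. Then
$$
\sum_re\left(\frac{R(r)}{p}\right)\ll_np^{1/2},
$$
where $r$ runs over the elements of $\mathbb F_p$ which are not poles of $R$.
\end{prop}

For prime powers we use the stationary phase method.

\begin{lem}\label{stationary}
Let $\kappa,\alpha\geq 1$ and $c,t$ be integers. Let $G\in\Z[X]$ be zero, or have all its coefficients of $p$-adic valuation greater than $v_p(c\kappa(\kappa+1))$. Then
$$
\sideset{}{^*}\sum_{r\bmod p^\alpha}e\left(\frac{c\bar r^{\kappa}+G(\bar r)+tr}{p^\alpha}\right)\ll_\kappa p^{\alpha/2}(c,p^\alpha)^{1/2}.
$$
\end{lem}

\begin{proof}
The bound is trivial if $p^\alpha\mid c$. If $v_p(c)=\mu<\alpha$, then $c\bar r^\kappa+G(\bar r)$ modulo $p^\alpha$ depends only on $r$ modulo $p^{\alpha-\mu}$. So the sum vanishes unless $p^\mu\mid t$, in which case it is $p^\mu$ times a sum of the same shape modulo $p^{\alpha-\mu}$. We may therefore suppose that $p\nmid c$. If $\alpha=1$, we apply Proposition \ref{weil} when $p\nmid\kappa$ and the trivial bound otherwise.

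Suppose that $\alpha\geq 2$, and put $f=\lfloor\alpha/2\rfloor$ and $\rho=v_p(\kappa(\kappa+1))$. The function
$$
g(r)=cr^{-\kappa}+G(r^{-1})+tr
$$
has Taylor coefficients in $\Z_p$ at every $r\in\Z_p^\times$, and $v_p(g''(r))=\rho$. Therefore
\begin{equation}\label{hensel}
v_p\big(g'(r+z)-g'(r)\big)=\rho+v_p(z)\qquad\text{whenever }v_p(z)>\rho.
\end{equation}
We claim that $g'(r)\equiv 0\pmod{p^f}$ has $O_\kappa(1)$ solutions modulo $p^f$. If $\rho=0$, then by \eqref{hensel} they are distinct modulo $p$. They satisfy $tr^{\kappa+1}\equiv c\kappa\pmod p$, so there are at most $\kappa+1$ of them. If $\rho\geq 1$, then by \eqref{hensel} there are at most $p^{2\rho+1}\leq(\kappa(\kappa+1))^3$.

Replacing $r$ by $r+p^{\alpha-f}z$ and averaging over $z$ modulo $p^f$, we see that only these classes modulo $p^f$ contribute to the sum. Each contributes at most $p^{\alpha-f}$, which suffices if $\alpha$ is even or $\rho\geq 1$. In the remaining case $\alpha=2f+1$ and $p$ is odd. For a solution $r_0$ we then have
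$$
g(r_0+p^fz)\equiv g(r_0)+p^{2f}\left(p^{-f}g'(r_0)z+\tfrac12g''(r_0)z^2\right)\pmod{p^\alpha}.
$$
By the evaluation of quadratic Gauss sums, the class of $r_0$ contributes $p^{f+1/2}$ in absolute value.
\end{proof}

Taking $G=0$ and using the Chinese Remainder Theorem, we obtain
\begin{equation}\label{binomial}
\sideset{}{^*}\sum_{r\bmod Q}e\left(\frac{c\bar r^\kappa+tr}{Q}\right)\ll Q^{1/2+\epsilon}(c,Q)^{1/2}
\end{equation}
for all integers $Q\geq 1$, $c$ and $t$. Together with \eqref{eq-completion}, this also proves \eqref{PV}.

\subsection{Mean values}
By Hua's lemma \cite[Lemma 2.5]{Vaughan}, if $2j\geq 2^k$ then
\begin{equation}\label{hua}
\Big|\Big\{\bl\in\cL^{2j};\ \sum_{i=1}^{2j}\sigma_i\ell_i^k=0\Big\}\Big|\ll L^{2j-k+\epsilon}.
\end{equation}
For Theorem \ref{general} we also need the two-dimensional mean value theorem of Parsell, Prendiville and Wooley.

\begin{prop}\label{PPW}
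Let $\kappa\geq 2$, let $\cF=\{(x,y)\in\Z_{\geq 0}^2;\ 1\leq x+y\leq\kappa\}$ and let $s=(\kappa+1)|\cF|$. For any signs $\sigma_1',\ldots,\sigma_{2s}'$, any integers $N_{x,y}$ and any $X\geq 1$, the system
$$
\sum_{i=1}^{2s}\sigma_i'\ell_i^xd_i^y=N_{x,y}\qquad((x,y)\in\cF)
$$
has $O(X^{4s-\deg\cF+\epsilon})$ solutions in integers $0\leq\ell_i,d_i\leq X$.
\end{prop}

\begin{proof}
By orthogonality and the triangle inequality, the number of solutions is largest when half of the signs are positive and all the $N_{x,y}$ vanish. That system is invariant under translations, and the bound for it is \cite[Theorem 1.1]{PPW}, in dimension $2$ and degree $\kappa$.
\end{proof}

\section{Study of $\fS$}

We keep the notation and the assumptions of Section \ref{initial}.

\subsection{Square moduli}
Here a single equation is enough to lower the modulus, and we can sum over $\bd$ with little loss.

\begin{prop}\label{prop-square}
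Let $q=m^2$, $M=m$, $\cE=\{(k,0)\}$ and $j=2^{k-1}+2$. For every integer $a$ we have
$$
\fS\ll m^{1+\epsilon}L^{2j-k}\left(L^{-2}+(a,m)^{1/2}L^{k+1}m^{-1/2}\right).
$$
\end{prop}

\begin{proof}
The set $\cT$ is defined by the equation
\begin{equation}\label{one-eq}
\sum_{i=1}^{2j}\sigma_i\ell_i^k=0.
\end{equation}
By \eqref{wu}, there are $O(L^j)$ tuples $\bl$ with $u\leq 1$. Since $j\geq k+2$, inequality \eqref{trivial2} shows that they contribute $O(mL^{2j-k-2})$.

We now fix a solution $\bl$ of \eqref{one-eq} with $u\geq 2$. In view of \eqref{hua}, it suffices to prove that
\begin{equation}\label{goal}
\sum_{\bd}\Sigma(\bl,\bd)=\sum_{r=1}^m\prod_{i=1}^{2j}F_i(n_i)\ll m^{1+\epsilon}L^{-2}+(a,m)^{1/2}m^{1/2+\epsilon}L^{k+1},
\end{equation}
where $n_i=n_{\ell_i}(r)$. We regard $d_i=d_{\ell_i}(r)$ and $b_i$ as functions of $r$, so that $\ell_in_i=r+b_im$. Put
$$
D(r):=\sum_{i=1}^{2j}\sigma_i\ell_i^kb_i=\sum_{i=1}^{2j}\sigma_i\ell_i^kd_i+B\sum_{i=1}^{2j}\sigma_i\ell_i^{k+1}.
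$$
The values of $D(r)$ lie in an interval $\mathcal D$ of length $O(L^{k+1})$. Moreover, \eqref{one-eq} gives
\begin{equation}\label{D-linear}
mD(r)=\sum_{i=1}^{2j}\sigma_i\ell_i^{k+1}n_i.
\end{equation}

We have $(n_i,m)=1$ if and only if $(r,m)=1$, and in this case
$$
\bar n_i^k\equiv\ell_i^k\left(\bar r^k-kb_im\bar r^{k+1}\right)\pmod{m^2}.
$$
When we sum over $i$ with the signs $\sigma_i$, the terms in $\bar r^k$ cancel by \eqref{one-eq}. Hence the sum in \eqref{goal} equals $\sum_{D\in\mathcal D}\Sigma_D$, where
$$
\Sigma_D:=\sum_{\substack{1\leq r\leq m,\ (r,m)=1\\ D(r)=D}}e\left(-\frac{kaD\bar r^{k+1}}{m}\right)\prod_{i=1}^{2j}\mathbf 1_I(n_i)e(\sigma_i\beta n_i).
$$
We bound $\Sigma_D$ in two ways.

Let $i_1,i_2$ be two isolated indices. Once $D$ and the other $d_i$ are given, so is $\sigma_{i_1}\ell_{i_1}^kd_{i_1}+\sigma_{i_2}\ell_{i_2}^kd_{i_2}$. This determines $d_{i_1}$ modulo $\ell_{i_2}$, and so leaves at most two choices for $(d_{i_1},d_{i_2})$. Thus $O(L^{w-2})$ vectors $\bd$ correspond to a given $D$, and \eqref{trivial} yields
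\begin{equation}\label{first}
\Sigma_D\ll mL^{-2}.
\end{equation}

For the second bound, we use \eqref{D-linear} to write the characteristic function of the condition $D(r)=D$ as
$$
\int_0^1e(-\xi D)\prod_{i=1}^{2j}e\left(\frac{\sigma_i\xi\ell_i^{k+1}n_i}{m}\right)d\xi.
$$
Define
$$
\phi_{i,\xi}(z):=\sum_{\substack{n\in I\\ n\equiv z\ (\mathrm{mod}\ m)}}e\left(\sigma_i\Big(\beta+\frac{\xi\ell_i^{k+1}}{m}\Big)n\right).
$$
By \eqref{J}, the only term which can occur in $\phi_{i,\xi}(\bar\ell_ir)$ is $n=n_i$. Therefore
$$
\Sigma_D=\int_0^1e(-\xi D)\sideset{}{^*}\sum_{r\bmod m}e\left(-\frac{kaD\bar r^{k+1}}{m}\right)\prod_{i=1}^{2j}\phi_{i,\xi}(\bar\ell_ir)\,d\xi.
$$
By Lemma \ref{completion}, the product is a function of $r$ of period $m$ whose norm $\|\cdot\|_A$ is $O((\log m)^{2j})$, uniformly in $\xi$. Expanding it in additive characters and applying \eqref{binomial}, we get
\begin{equation}\label{second}
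\Sigma_D\ll m^{1/2+\epsilon}(a,m)^{1/2}(D,m)^{1/2}.
\end{equation}

There are $O(\tau(m))$ integers $D\in\mathcal D$ with $(D,m)>L^{k+1}$, and for these we use \eqref{first}. For the others we use \eqref{second}, together with
$$
\sum_{\substack{D\in\mathcal D\\ (D,m)\leq L^{k+1}}}(D,m)^{1/2}\ll\sum_{\substack{g\mid m\\ g\leq L^{k+1}}}g^{1/2}\,\frac{L^{k+1}}{g}\leq\tau(m)L^{k+1}.
$$
This proves \eqref{goal}.
\end{proof}

\subsection{General moduli}
In this subsection we assume the hypotheses of Theorem \ref{general}, and also that $q>M^{2-\eta}$. Since $q/(q,M^h)$ divides $q_0$, there is a least integer $\nu$ such that
$$
Q:=\frac{q}{(q,M^\nu)}\leq M^{2-\eta},
$$
and $1\leq\nu\leq h$. By minimality $Q>M^{1-\eta}$. As $\eta\leq 1/2$, it follows that
\begin{equation}\label{size-Q}
\left(\frac MQ+1\right)Q^{1/2}\leq 2M^{1-\eta/2}.
\end{equation}
Put $\kappa=k+\nu$, let $\cF$ and $s$ be as in Proposition \ref{PPW}, and choose
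\begin{equation}\label{choice}
\cE=\{(x,y)\in\cF;\ x\geq k,\ x+y<\kappa\},\qquad j=s+\deg\cE+1.
\end{equation}
For $\mu\geq 0$ we put
\begin{equation}\label{Dmu}
D_\mu:=\sum_{i=1}^{2j}\sigma_i\ell_i^kb_i^\mu=\sum_{y=0}^{\mu}\binom{\mu}{y}B^{\mu-y}W_{k+\mu-y,\,y}.
\end{equation}
Every configuration in $\cT$ satisfies $D_0=\cdots=D_{\nu-1}=0$.

\begin{lem}\label{generic}
For every $(\bl,\bd)\in\cT$ and every index $i_0$ we have
$$
\Sigma(\bl,\bd)\ll M^{1-\eta/2+\epsilon}(D_\nu,q)^{h/2}\prod_{i\neq i_0}(b_{i_0}-b_i,q)^{1/2}.
$$
\end{lem}

\begin{proof}
Consider the rational function
$$
R(X):=\sum_{i=1}^{2j}\frac{\sigma_i\ell_i^k}{(X+b_iM)^k}.
$$
Put $\Psi(r)=e(aR(r)/q)$ if all the $r+b_iM$ are prime to $q$, the inverses being taken modulo $q$, and put $\Psi(r)=0$ otherwise.

In \eqref{def-Sigma}, the conditions $(r+b_iM)/\ell_i\in I$ restrict $r$ to an interval $I'\subset[1,M]$. The terms involving $\beta$ give a phase which is an affine function of $r$. The congruence modulo $\Lambda$ is detected by an average of $\Lambda$ additive characters. Hence
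\begin{equation}\label{sup}
|\Sigma(\bl,\bd)|\leq\sup_{\gamma\in\R}\bigg|\sum_{r\in I'}\Psi(r)e(\gamma r)\bigg|.
\end{equation}
By the Chinese Remainder Theorem, $\Psi=\prod_{p^\alpha\|q}\Psi_p$. Here $\Psi_p(r)=e(a_pR(r)/p^\alpha)$ for some $a_p$ prime to $p$ if $p$ divides none of the $r+b_iM$, and $\Psi_p(r)=0$ otherwise. For $p\mid Q$, put $\alpha'=v_p(Q)$. We shall see that $\Psi_p$ has period $p^{\alpha'}$, and we shall estimate
$$
U_p:=\max_{t\in\Z}\bigg|\sum_{r\bmod p^{\alpha'}}\Psi_p(r)e\left(\frac{tr}{p^{\alpha'}}\right)\bigg|.
$$

Suppose first that $p\nmid M$. Then $\alpha=\alpha'=1$. If $p>k$ and $p$ divides none of the differences $b_{i_0}-b_i$ with $i\neq i_0$, then $a_pR(X)+tX$ modulo $p$ has a pole of order exactly $k$ at $-b_{i_0}M$, and Proposition \ref{weil} applies. Otherwise we use $U_p\leq p$. In all cases,
\begin{equation}\label{U1}
U_p\ll p^{1/2}\prod_{i\neq i_0}(b_{i_0}-b_i,p)^{1/2}.
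\end{equation}

Suppose now that $f:=v_p(M)\geq 1$. Then $\Psi_p$ is supported on the integers prime to $p$, and for those we have, in $\Z_p$,
$$
R(r)=\sum_{\mu\geq\nu}\binom{-k}{\mu}D_\mu M^\mu r^{-k-\mu}.
$$
If $\alpha\leq\nu f$, that is, if $p\nmid Q$, then $\Psi_p$ is the characteristic function of the integers prime to $p$, and $\|\Psi_p\|_A\leq 2$.

If $\alpha>\nu f$, then $\alpha'=\alpha-\nu f$. Moreover $\alpha'\leq hf$, because $\alpha\leq hf+1$. For $p\nmid r$ we have
$$
\Psi_p(r)=e\left(\frac{c\bar r^\kappa+G(\bar r)}{p^{\alpha'}}\right),\qquad c=a_p\left(\frac{M}{p^f}\right)^{\nu}\binom{-k}{\nu}D_\nu,
$$
with some $G\in p^f\Z[X]$. If $p^f\nmid c\kappa(\kappa+1)$, Lemma \ref{stationary} gives $U_p\ll p^{\alpha'/2}(D_\nu,p^\alpha)^{1/2}$. If $p^f\mid c\kappa(\kappa+1)$, then $(D_\nu,p^\alpha)\gg p^f$, and we use $U_p\leq p^{\alpha'}\leq p^{\alpha'/2}p^{hf/2}$. In both cases,
\begin{equation}\label{U2}
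U_p\ll p^{\alpha'/2}(D_\nu,p^\alpha)^{h/2}.
\end{equation}

We return to \eqref{sup}. Expanding the factors $\Psi_p$ with $p\nmid Q$ in additive characters, we absorb them into $e(\gamma r)$ at the cost of a factor $2^{\omega(q)}$. The remaining product has period $Q$, and its complete sums are bounded by $\prod_{p\mid Q}U_p$. Since $q\leq M^{h+2}$, a constant factor for each prime dividing $q$ costs $O(M^\epsilon)$ in total. The lemma follows from \eqref{eq-completion}, \eqref{U1}, \eqref{U2} and \eqref{size-Q}.
\end{proof}

It remains to show that the greatest common divisors in Lemma \ref{generic} are rarely large.

\begin{prop}\label{prop-general}
With the choices \eqref{choice}, we have
\begin{equation}\label{eq-general}
\fS\ll M^{1+\epsilon}L^{2j-\deg\cE-1}+M^{1-\eta/2+\epsilon}L^{5j+h}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{wu}, there are $O(L^{j+s})$ tuples $\bl$ with $u\leq 2s+1$. Since $j+s=2j-\deg\cE-1$, their contribution is acceptable by \eqref{trivial2}.

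From now on $u\geq 2s+2$. The relation $\ell_i=\ell_{i'}$ defines a partition of $\{1,\ldots,2j\}$ into $w$ blocks. There are $O(1)$ such partitions, and we fix one. A configuration is then given by one pair $(\ell,d)\in[0,2L]^2$ for each block. Let $i_0$ be the first isolated index. We call a configuration in $\cT$ \emph{exceptional} if
\begin{enumerate}
\item[(i)] $(b_{i_0}-b_i,q)>L$ for some $i\neq i_0$, or
\item[(ii)] $(D_\nu,q)>L$.
\end{enumerate}
We claim that the number of exceptional configurations is
\begin{equation}\label{count}
\ll M^\epsilon L^{2w-\deg\cE-1}.
\end{equation}
Note that the vector $\mathbf W=(W_{x,y})_{(x,y)\in\cF}$ takes $O(L^{\deg\cF-\deg\cE})$ values on $\cT$. Moreover, if we prescribe $\mathbf W$ and all the pairs except those at $2s$ isolated indices, then by Proposition \ref{PPW} these last pairs can be chosen in
\begin{equation}\label{free}
O\big(L^{4s-\deg\cF+\epsilon}\big)
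\end{equation}
ways.

In case (i), fix $i$ and select $2s$ isolated indices different from $i_0$ and $i$. Consider the other $w-2s$ pairs. When all their coordinates except $d_{i_0}$ are given, each divisor $g>L$ of $q$ allows at most two values of $d_{i_0}$ with $g\mid b_{i_0}-b_i$. So these pairs can be chosen in $O(\tau(q)L^{2(w-2s)-1})$ ways. Multiplying by the number of values of $\mathbf W$ and by \eqref{free}, we obtain \eqref{count}.

In case (ii), formula \eqref{Dmu} shows that $D_\nu$ is the sum of $W_{k,\nu}$ and of a fixed integral linear combination of other coordinates of $\mathbf W$. Also $(k,\nu)\in\cF\setminus\cE$. When the other coordinates are given, each divisor $g>L$ of $q$ allows only $O(L^{\kappa-1})$ of the $O(L^\kappa)$ values of $W_{k,\nu}$ to satisfy $g\mid D_\nu$. So $\mathbf W$ takes $O(\tau(q)L^{\deg\cF-\deg\cE-1})$ values. We select any $2s$ isolated indices, choose the other pairs in $O(L^{2(w-2s)})$ ways, and apply \eqref{free}. This gives \eqref{count} again.

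By \eqref{trivial} and \eqref{count}, the exceptional configurations contribute $O(M^{1+\epsilon}L^{w-\deg\cE-1})$. As $w\leq 2j$, this is bounded by the first term of \eqref{eq-general}. There remain $O(L^{4j})$ configurations, and for each of them Lemma \ref{generic} gives
$$
\Sigma(\bl,\bd)\ll M^{1-\eta/2+\epsilon}L^{j+h}.
$$
They account for the second term.
\end{proof}

\section{Proof of the main theorems}

All the statements are trivial when $M$, $q$ or $m$ is bounded, so we may suppose these numbers large.

\begin{proof}[Proof of Theorem \ref{general}]
If $q\leq M^{2-\eta}$, then \eqref{PV} gives $K\ll M^{1-\eta/2+\epsilon}$. Otherwise we make the choices \eqref{choice}. Lemma \ref{holder} and Proposition \ref{prop-general} yield
$$
|K|^{2j}\ll M^{2j+\epsilon}\left(L^{-1}+L^{\deg\cE+3j+h}M^{-\eta/2}\right).
$$
We take $L=M^\lambda$ with
$$
\lambda=\frac{\eta}{2(\deg\cE+3j+h+1)}\leq\frac1{2j},
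$$
and obtain $K\ll M^{1-\lambda/(2j)+\epsilon}$. The numbers $j$ and $\lambda$ depend only on $k,h,\eta$ and on $\nu\in\{1,\ldots,h\}$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eta\leq 1/2$. Let $p_1>p_2>\cdots>p_t$ be the primes which divide $q$ exactly once, and put
$$
q_0=\prod_{i\text{ odd}}p_i,\qquad m=\prod_{i\text{ even}}p_i\prod_{\substack{p^\alpha\|q\\ \alpha\geq 2}}p^{\lfloor\alpha/2\rfloor}.
$$
Then $m\leq q^{1/2}$ and $q\mid q_0m^3$. Let $M$ be the least multiple of $m$ such that $M\geq q^{1/2}$. We have $M\leq 2q^{1/2}\leq q$ and $q\mid q_0M^3$.

If $t\geq 1$, the inequalities $p_3<p_2$, $p_5<p_4,\ldots$ give
$$
q_0^2\leq p_1\cdot p_1p_2\cdots p_t\leq q^{2-\eta},
$$
so that $q_0\leq M^{2-\eta}$. This also holds if $t=0$, since then $q_0=1$. Thus Theorem \ref{general} applies with $h=3$. Cutting $I$ into at most $|I|/M+1$ intervals, each containing at most $M$ integers, we obtain \eqref{eq-main}.
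\end{proof}

\begin{proof}[Proof of Theorem \ref{square}]
By Lemma \ref{holder} and Proposition \ref{prop-square},
$$
|K|^{2j}\ll(a,m)^{1/2}m^{2j+\epsilon}\left(L^{-2}+L^{k+1}m^{-1/2}\right).
$$
We take $L=m^{1/(2j+2)}$. Since $k+3\leq j+1$, we have $L^{k+3}\leq m^{1/2}$. The last factor is therefore $O(m^{-1/(j+1)})$, and it remains to take $2j$-th roots.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Fouvry}]
We detect the congruence modulo $v$ by an average of $v$ additive characters. It is then enough to bound $K_2(I;a,\beta,m^2)$ for $I=(N,N_1]$, uniformly in $\beta$. We may either cut $I$ into $O(N/m)$ intervals and apply Theorem \ref{square}, or apply \eqref{PV}. Hence
$$
K_2(I;a,\beta,m^2)\ll(a,m^2)^{1/2}m^\epsilon\min\big(Nm^{-1/40},\,m\big).
$$
The minimum is at most $(Nm^{-1/40})^{40/41}m^{1/41}=N^{40/41}$. Since $m\leq N$, this proves \eqref{eq-Fouvry}.
\end{proof}

\end{document}
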